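\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\setlist[enumerate]{label={\it(\roman*)},itemsep=0pt}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Func}{Func}
\DeclareMathOperator{\Bal}{Bal}
\DeclareMathOperator{\id}{id}
\newcommand{\Bim}{\mathrm{Bim}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Mod}{\text{-}\mathrm{Mod}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\vN}{\mathrm{vN3}}
\newcommand{\W}{\mathrm{W}^*}
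\newcommand{\ab}{\mathrm{abs}}
\newcommand{\mo}{\mathrm{mp}}
\newcommand{\hot}{\mathbin{\hat\otimes}}
\newcommand{\sot}{\mathbin{\bar\otimes}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\X}{\mathbb X}

\begin{document}
\title{A 3-category of bicommutant categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a Connes fusion of module $\W$-categories. With it, we assemble a class of bicommutant categories, including those that come from fusion categories and from finite index conformal nets, into a symmetric monoidal $3$-category. Such a bicommutant category is dualizable if and only if it has a split property. It is fully dualizable if and only if, in addition, its Drinfeld centre is a fusion category. In particular, the category of solitons of a finite index conformal net is fully dualizable, as required by Henriques' proposal for the value of Chern--Simons theory on a point.
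\end{abstract}

\section{Introduction}

Bicommutant categories are to $\W$-categories what von Neumann algebras are to Hilbert spaces. Henriques introduced them in \cite{H1}, as the kind of object that Chern--Simons theory should assign to a point. Examples were obtained from unitary fusion categories in \cite{HP1}, and from conformal nets in \cite{H2}. For these examples to generate field theories, they must be fully dualizable objects of a symmetric monoidal $3$-category. That step is left as a conjecture in \cite[\S1]{H2}, subject to unspecified finiteness conditions. Henriques, Nivedita and Penneys \cite{HNP} have developed the theory one categorical level down, and have suggested that the absorbing objects of a bicommutant category should serve as its $L^2$-space.

In this paper, we construct the $3$-category and determine the finiteness conditions. Our starting point is that the fusion $M\boxtimes_TN$ of two module categories can be built in the manner of a spatial tensor product: one embeds $M$ and $N$ into $T$, and takes the von Neumann algebras that their morphisms generate there, together with the associators.

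An object $\Omega\neq0$ of a $\W$-tensor category $T$ is \emph{absorbing} if $x\otimes\Omega\cong\Omega\cong\Omega\otimes x$ for all $x\ne0$. Its summands form an ideal $T^\ab$. We call $T$ \emph{standard} if it has an absorbing object, and there is a non-zero module functor
\[
\Func(T^\ab,\Hilb)\longrightarrow T^\ab.
\]
The last condition is a weak form of Frobenius reciprocity, $\langle x\otimes a,b\rangle\cong\langle a,\overline x\otimes b\rangle$, for the $\Hilb$-valued inner product on $T^\ab$. The \emph{standard form} of $T$ is $L^2T:=T^\ab\boxtimes_TT^\ab$, and a module $M$ is \emph{normal} if $T^\ab\boxtimes_TM=M$. By a \emph{standard bicommutant category} we mean a bicommutant category $T\to\Bim(R)$ for which $T$ is standard and $R\Mod$ is a normal module. This class contains the examples of \cite{HP1} and \cite{H2}, and it is closed under commutants.

\begin{thmalpha}\label{A}
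Standard $\W$-tensor categories, normal bimodules, bimodule functors, and bimodule natural transformations form a symmetric monoidal $3$-category $\vN$. Composition of $1$-morphisms is fusion, and the identity of $T$ is $L^2T$. The endomorphisms of the unit object are the small $\W$-categories. The standard bicommutant categories span a full symmetric monoidal subcategory.
\end{thmalpha}

The von Neumann bicommutant theorem takes the following form. Here $\mo$ reverses the order of the tensor product.

\begin{thmalpha}\label{B}
Let $T$ be a unital standard $\W$-tensor category, let $M$ be an irreducible normal $T$-module, and let $T'=\End_T(M)$. Then:
\begin{enumerate}
\item $T'$ is standard, and $M$ is an irreducible normal $T'$-module.
\item $M$ is an equivalence between $T$ and $(T')^\mo$ in $\vN$.
\item $T''$ is the category of right module endofunctors of $L^2T$. In particular, it does not depend on $M$.
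\item $T'\to T'''$ is an equivalence.
\end{enumerate}
\end{thmalpha}

We say that $T$ is \emph{split} if the actions of $\End(\Omega)$ on the two outer factors of $\Omega\otimes\Omega\otimes\Omega$ extend to the spatial tensor product. Our main result is:

\begin{thmalpha}\label{C}
Let $T$ be a standard bicommutant category, with Drinfeld centre $Z(T)$.
\begin{enumerate}
\item $T$ is dualizable if and only if it is split.
\item $T$ is fully dualizable if and only if it is split and $Z(T)$ is a fusion category. In that case $Z(T)$ is modular.
\item $T$ is invertible if and only if it is split and $Z(T)\simeq\Hilb$.
\end{enumerate}
\end{thmalpha}

\begin{thmalpha}\label{D}
Unitary fusion categories, their commutants, and the categories of solitons of finite index conformal nets are fully dualizable standard bicommutant categories.
\end{thmalpha}

By the cobordism hypothesis \cite{Lu}, each of these categories is the value on a point of a fully extended framed $3$-dimensional field theory, whose value on the circle is its Drinfeld centre. For the loop group net of $SU(n)$ at level $k$, that theory assigns $\Rep^k(\Omega G)$ to the point and $\Rep^k(LG)$ to the circle, as proposed in \cite{H1}. The cobordism hypothesis is used only for this interpretation. We do not compare the resulting $3$-manifold invariants with those of Reshetikhin--Turaev, we do not equip $\vN$ with dagger structures, and we do not claim that every bicommutant category is standard.

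Three other targets for such theories are closely related to ours. Fusion categories are fully dualizable among finite tensor categories \cite{DSS}, but only produce modular categories of trivial Witt class. Finite index conformal nets are fully dualizable in a $3$-category of nets and defects \cite{BDH5}. Freed, Scheimbauer and Teleman \cite{FST} enlarge the $3$-category of fusion categories by abstractly adjoining the missing point generators. In $\vN$, the generators are actual tensor categories, and fusion categories and conformal nets are covered by a single criterion.

The idea of a categorified Connes fusion belongs to the programme of Henriques, Nivedita and Penneys. Work on it, with applications to solitons, has been announced by Nivedita \cite{N}; we have not compared that construction with ours. Products of invertible bimodules over rigid $\mathrm C^*$-tensor categories appear in \cite{NY}, and module $\W$-categories for quantum groups are studied in \cite{DR}. Our use of non-unital tensor categories imitates the Morita theory of idempotent rings. The proof of Theorem~\ref{C} rests on a Morita equivalence between $T\hot T^\mo$ and the centre, which for fusion categories is due to M\"uger \cite{Mu}.

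\paragraph{\large Table of analogies}
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{p{7.2cm}|p{7.9cm}}
\hline
A Hilbert space $H$, and $B(H)$. & A small $\W$-category $M$, and $\End(M)$.\\\hline
A factor $A$. & A standard bicommutant category $T$.\\\hline
Connes fusion $H\boxtimes_AK$. & Fusion $M\boxtimes_TN$.\\\hline
The standard form $L^2A$. & The standard form $L^2T$.\\\hline
A faithful normal module is an invertible $A$-$(A')^{\mathrm{op}}$-bimodule. & An irreducible normal module is an invertible $T$-$(T')^\mo$-bimodule.\\\hline
The bicategory $\mathrm{vN2}$. & The $3$-category $\vN$.\\\hline
$A$ is of type I. & $T$ is split.\\\hline
\end{tabular}
\end{center}

\paragraph{\large Summary of notations and definitions:}
\begin{itemize}[label=-,itemsep=-2pt]
\item Small categories, maximal objects, $C^\vee$, $\hot$, spatial functors \hfill Section~\ref{sec:background}
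\item Total balanced functors \hfill Definition~\ref{def:total}
\item Integrable modules, and their fusion $\boxtimes_T$ \hfill Definition~\ref{def:fusion}
\item Standard categories, normal and irreducible modules, $L^2T$ \hfill Definition~\ref{def:standard}
\item Reduced categories \hfill Definition~\ref{def:reduced}
\item Split categories, finite morphisms \hfill Definitions~\ref{def:split} and~\ref{def:finite}
\end{itemize}

\section{$\W$-categories and module categories}\label{sec:background}

We begin with conventions, and with the facts that we need from \cite[\S3, \S4, \S6]{HNP}.

All Hilbert spaces are separable. Our $\W$-categories are essentially small, idempotent complete, and closed under countable direct sums, and their endomorphism algebras have separable preduals. Functors are normal $*$-functors, multilinear functors are normal in each variable, natural transformations are bounded, and coherence isomorphisms are unitary. Functors and natural transformations, linear or multilinear, extend essentially uniquely from generating full subcategories. We use this constantly.

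A functor is faithful if and only if it kills no non-zero object. It is \emph{dominant} if its image generates. A $\W$-category is \emph{small} if it has a generator or, equivalently, if it is of the form $R\Mod$ for a von Neumann algebra $R$. A small category has a unique generator $c$ with $c\cong c^{\oplus\infty}$, up to isomorphism. This \emph{maximal} object contains every other object as a summand.

For $C$ small, put $C^\vee:=\Func(C,\Hilb)$. The $\Hilb$-valued inner product gives an equivalence $\overline C\to C^\vee$, $c\mapsto\langle c,-\rangle$, and $C^{\vee\vee}\simeq C$. The generators of $C^\vee$ are the faithful functors. A functor $F$ is dominant if and only if its transpose $F^\vee$ is faithful.

We write $C\hot D$ for the completed tensor product. It is generated by objects $c\otimes d$, with $\End(c\otimes d)=\End(c)\sot\End(d)$. A tensor product of faithful functors is faithful, and $(C\hot D)^\vee\simeq C^\vee\hot D^\vee$ for $C$ and $D$ small. We call a bilinear functor on $C\times D$ \emph{spatial} if it factors through $C\hot D$. This may be tested on generators, and after composing with a faithful functor.

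\begin{lem}\label{lem:bicom}
Let $J:P\to Q$ be a faithful functor between small categories. If $J^\vee$ is fully faithful, then $J$ is an equivalence.
\end{lem}
\begin{proof}
Let $p$ be a generator of $P$. As $J$ is dominant, $Jp$ generates $Q$. Let $\phi\in Q^\vee$ be faithful. The commutants of $\End(Jp)$ and of $\End(p)$ on the Hilbert space $\phi(Jp)$ are $\End(\phi)$ and $\End(\phi J)$. These agree, so $\End(p)=\End(Jp)$ by the bicommutant theorem.
\end{proof}

Our \emph{tensor categories} are $\W$-tensor categories, but they need not have a unit unless they are called unital. No unit axiom is imposed on modules. Apart from $T$ itself, all $T$-modules are small. From now on, products and actions are written by juxtaposition, associators are suppressed, and $\otimes$ is kept for external products. If $M$ is a left module, then $M^\vee$ is a right module, with $(\phi x)(m)=\phi(xm)$, and vice versa. We write $\End_T$, $\End_{\text-T}$ and $\End_{T\text-T}$ for the categories of left module, right module, and bimodule endofunctors.

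The \emph{commutant} of $T$ on a left module $M$ is $T':=\End_T(M)$. It acts on $M$ in turn, and there is a canonical functor $T\to T''$. If $M=R\Mod$, then $\End(M)=\Bim(R)$, and $T'$ is the category of bimodules equipped with a unitary half-braiding with $T$. A \emph{bicommutant category} \cite{H2} is a unital bi-involutive tensor category with a bi-involutive functor $T\to\Bim(R)$, for $R$ a hyperfinite factor, such that $T\to T''$ is an equivalence. The commutant of a bi-involutive representation is again bi-involutive \cite[\S2.2]{H2}.

Finally, a \emph{fusion category} is a unital tensor category with simple unit that is generated by finitely many simple objects, all dualizable. Thus, it is the completion of a unitary fusion category under countable direct sums.

\section{Connes fusion of module categories}

Let $M_1,\ldots,M_n$ be small categories, where $M_i$ is a right $T_i$-module, $M_{i+1}$ is a left $T_i$-module, and the inner ones are bimodules. A \emph{balanced functor} $\beta:M_1\times\cdots\times M_n\to P$ is a multilinear functor with natural unitaries
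\[
\beta(\ldots,mx,m',\ldots)\cong\beta(\ldots,m,xm',\ldots)\qquad(x\in T_i),
\]
called balancings. They are required to be multiplicative in $x$, and to commute for different $i$. Balanced functors, and the natural transformations that commute with the balancings, form a $\W$-category $\Bal(M_\bullet;P)$.

\begin{defn}\label{def:total}
A balanced functor $\beta$ with small target $P$ is \emph{total} if
\[
-\circ\beta:\Func(P,Q)\to\Bal(M_\bullet;Q)
\]
is fully faithful for every $Q$.
\end{defn}

\begin{lem}\label{lem:total}\mbox{}
\begin{enumerate}
\item Every balanced functor factors as a total one followed by a faithful functor.
\item If $J$ is faithful, and both $\beta$ and $J\beta$ are total, then $J$ is an equivalence.
\item Let $\beta$ be total with target $P$, and let $\gamma$ be balanced with target $Q$. Suppose that $F\beta\cong J\gamma$ as balanced functors, for some $F:P\to U$ and some faithful $J:Q\to U$. Then there is a functor $\tilde F:P\to Q$ with $\tilde F\beta\cong\gamma$ and $J\tilde F\cong F$. If $F$ is faithful, so is $\tilde F$.
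\end{enumerate}
\end{lem}
\begin{proof}
{\it(i)} Given $\beta$, consider the category whose objects are the tuples $v=(m_1,\ldots,m_n)$, and whose morphisms $v\to w$ are all the morphisms $\beta(v)\to\beta(w)$. Inside it, take the smallest ultraweakly closed linear $*$-subcategory that contains the morphisms $\beta(f_1,\ldots,f_n)$ and the balancings. Let $W$ be its completion. It is small, as the tuple of maximal objects generates it. By construction, $\beta=J\beta_0$ with $\beta_0$ a balanced functor to $W$, and $J$ faithful.

Let $\eta:F\beta_0\Rightarrow F'\beta_0$ be balanced. The morphisms $f:v\to w$ such that $\eta$ is natural with respect to both $f$ and $f^*$ form an ultraweakly closed linear $*$-subcategory, which contains the generating morphisms. So $\eta$ extends uniquely to a natural transformation $F\Rightarrow F'$, and $\beta_0$ is total.

{\it(ii)} The hypotheses imply that $J^\vee$ is fully faithful. Apply Lemma~\ref{lem:bicom}.

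{\it(iii)} By {\it(i)} and {\it(ii)}, we may assume that $P=W$. Identify $F\beta(v)$ with $J\gamma(v)$. The morphisms $f:v\to w$ for which $F(f)$ lies in the ultraweakly closed space $J(\Hom(\gamma(v),\gamma(w)))$ again form an ultraweakly closed linear $*$-subcategory containing the generating morphisms. So we may set $\tilde F(v):=\gamma(v)$ and $\tilde F(f):=J^{-1}F(f)$.
\end{proof}

\begin{defn}\label{def:fusion}
A left or right $T$-module is \emph{integrable} if it admits a faithful module functor to $T$. Let $M$ be a right module and $N$ a left module, with faithful module functors $G:M\to T$ and $H:N\to T$. A balanced functor $\beta:M\times N\to P$ is a \emph{fusion} if it is total, and there is a faithful functor $J:P\to T$ such that
\[
J\beta(m,n)\cong G(m)H(n)
\]
as balanced functors. We then write $P=M\boxtimes_TN$ and $\beta(m,n)=m\boxtimes n$.
\end{defn}

By Lemma~\ref{lem:total}, the fusion exists, and it is unique up to an equivalence that is itself unique up to unique unitary isomorphism. Like the fusion of Hilbert spaces, it has two asymmetric descriptions.

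\begin{prop}\label{prop:fusion}
For a total functor $\beta:M\times N\to P$, the following are equivalent:
\begin{enumerate}
\item $\beta$ is a fusion.
\item There is a faithful $J_M:P\to M$ with $J_M\beta(m,n)\cong mH(n)$.
\item There is a faithful $J_N:P\to N$ with $J_N\beta(m,n)\cong G(m)n$.
\end{enumerate}
Consequently, $M\boxtimes_TN$ depends neither on $G$ nor on $H$.
\end{prop}
\begin{proof}
We have $G(mH(n))\cong G(m)H(n)$. Given $J_M$, take $J=GJ_M$. Given $J$, lift it along $G$ by Lemma~\ref{lem:total}{\it(iii)}. So {\it(i)} is equivalent to {\it(ii)} and, by symmetry, to {\it(iii)}. Condition {\it(ii)} does not involve $G$, and {\it(iii)} does not involve $H$.
\end{proof}

\begin{ex}\label{ex:hilb}
$M\boxtimes_\Hilb N=M\hot N$. Indeed, $M\times N\to M\hot N$ is total because $\End(m)$ and $\End(n)$ generate $\End(m\otimes n)$, and $G\otimes H$ is faithful.
\end{ex}

\begin{prop}\label{prop:assoc}
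Let all modules be integrable, and all bimodules be integrable on both sides.
\begin{enumerate}
\item Fusion is functorial for module functors and module natural transformations in each variable, and it preserves faithfulness of functors.
\item The fusion of an $S$-$T$-bimodule with a $T$-$U$-bimodule is an integrable $S$-$U$-bimodule.
\item For every bracketing, $M_1\times\cdots\times M_n\to M_1\boxtimes\cdots\boxtimes M_n$ is total. Any two bracketings are related by an equivalence of bimodules that is compatible with these total functors, and it is unique up to unique unitary isomorphism.
\end{enumerate}
\end{prop}
\begin{proof}
{\it(i)} For a module functor $F:M\to M'$ we have
\[
FJ_M(m\boxtimes n)\cong F(m)H(n)\cong J_{M'}(F(m)\boxtimes n).
\]
Lemma~\ref{lem:total}{\it(iii)} yields a functor $m\boxtimes n\mapsto F(m)\boxtimes n$, which is faithful if $F$ is. The other variable is treated with $J_N$. Natural transformations and coherence isomorphisms are induced by totality, and identities between them may be checked on the objects $m\boxtimes n$.

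{\it(ii)} The actions come from {\it(i)}. The faithful functor $J_M$ is $S$-linear and $J_N$ is $U$-linear, which gives integrability.

{\it(iii)} Let $\beta'$ and $\beta''$ be total, with targets a right $T$-module $P'$ and a left $T$-module $P''$, and let them be $T$-linear in their last and first variable respectively. By currying, natural transformations between bilinear functors on $P'\times P''$ correspond bijectively to those natural transformations between their composites with $\beta'\times\beta''$ that respect the balancings of $\beta'$ and $\beta''$. Compatibility with $T$-balancings can be checked on the generating objects $\beta'(v)$ and $\beta''(w)$. So $\beta'\boxtimes\beta''$ is total, and the first claim follows by induction.

By Proposition~\ref{prop:fusion}, each of $(M_1\boxtimes M_2)\boxtimes M_3$ and $M_1\boxtimes(M_2\boxtimes M_3)$ has a faithful functor to $M_2$ that turns its total functor into $(m_1,m_2,m_3)\mapsto G(m_1)\,m_2\,H(m_3)$. They are therefore equivalent, by parts {\it(iii)} and {\it(ii)} of Lemma~\ref{lem:total}. Arbitrary bracketings are connected by such moves. Uniqueness, and compatibility with the outer actions, follow from totality.
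\end{proof}

In the next two proofs, equalities between components of a natural transformation are understood modulo balancings.

\begin{lem}\label{lem:ideal}
Let $L\to T$ be a tensor functor whose image generates a two-sided ideal $A$. Let $M$ be a right $T$-module that is generated by the objects $ma$, for $a\in A$. Then a $T$-balanced functor on $M\times N$ is total if and only if it is total as an $L$-balanced functor.
\end{lem}
\begin{proof}
We show that an $L$-balanced natural transformation $\eta$ between $T$-balanced functors is $T$-balanced. It is $A$-balanced by naturality. For $x\in T$ and $a\in A$ we then have $\eta_{max,n}=\eta_{m,axn}=\eta_{ma,xn}$, and the objects $ma$ generate.
\end{proof}

\begin{lem}\label{lem:interchange}
For $i=1,2$, let $M_i$ and $N_i$ be integrable right and left $T_i$-modules, with $M_i\times T_i\to M_i$ dominant. Then the tensor product of the two fusions is a fusion:
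\[
(M_1\hot M_2)\boxtimes_{T_1\hot T_2}(N_1\hot N_2)\simeq(M_1\boxtimes_{T_1}N_1)\hot(M_2\boxtimes_{T_2}N_2).
\]
\end{lem}
\begin{proof}
The functors $G_1\otimes G_2$, $H_1\otimes H_2$ and $J_1\otimes J_2$ are faithful, so only totality is at issue. Let $F$ and $F'$ be functors out of the right hand side, and let $\eta$ be a balanced natural transformation between their restrictions. For $a_i\in T_i$ and $x\in T_1$,
\[
\eta_{m_1a_1x\otimes m_2a_2,\;n_1\otimes n_2}
=\eta_{m_1\otimes m_2,\;a_1xn_1\otimes a_2n_2}
=\eta_{m_1a_1\otimes m_2a_2,\;xn_1\otimes n_2}.
\]
So $\eta$ is $T_1$-balanced for fixed $(m_2,n_2)$, and is therefore natural for morphisms of $M_1\boxtimes N_1$. Likewise, it is natural for morphisms of $M_2\boxtimes N_2$. These two kinds of morphisms generate those of the tensor product.
\end{proof}

\section{Standard forms}

Absorbing objects were introduced in this context in \cite{HP1}. If $\Omega\in T$ is absorbing, then $\Omega\cong\Omega^{\oplus\infty}\Omega\cong\Omega^{\oplus\infty}$. So $\Omega$ is the maximal object of the small ideal $T^\ab$, which we usually denote by $A$. A product of non-zero objects of $T$ is non-zero, since $xy\Omega\cong\Omega$. After multiplying by $\Omega$, we may assume that a faithful module functor to $T$ takes its values in $A$.

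\begin{defn}\label{def:standard}
Let $T$ be a tensor category with an absorbing object.
\begin{itemize}[itemsep=0pt]
\item $T$ is \emph{standard} if there is a non-zero left module functor $Q:A^\vee\to A$.
\item A left module $M$ is \emph{normal} if it is integrable and the action $A\times M\to M$ is total. By Proposition~\ref{prop:fusion}{\it(iii)}, this says that the action identifies $A\boxtimes_TM$ with $M$. Normal right modules are defined in the same way, and a bimodule is normal if it is so on both sides.
\item A left module $M\ne0$ is \emph{irreducible} if $\Omega m$ generates $M$ for every $m\neq0$.
\item The \emph{standard form} of $T$ is the bimodule $L^2T:=A\boxtimes_TA$.
\end{itemize}
\end{defn}

By Proposition~\ref{prop:assoc}, if ${}_SM_T$ is normal over $S$, then so is $M\boxtimes_TN$. If $T$ is unital, then so is every normal module, because the unitaries $1(am)\cong am$ are balanced. A normal module of the form $R\Mod$, with $R$ a factor, is irreducible.

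For a left module $M$ and $\phi\in M^\vee$, there is a left module functor
\begin{equation}\label{eq:coinduced}
H_\phi:M\to A^\vee,\qquad H_\phi(m)(a):=\phi(am).
\end{equation}
If $X$ is a module functor with target $M$, then $H_\phi\circ X\cong H_{\phi\circ X}$.

\begin{lem}\label{lem:standard}
Let $T$ have an absorbing object.
\begin{enumerate}
\item If $T$ is standard, then $Q$ is faithful, and $T^\mo$ is standard. A left module $M$ is then integrable if and only if $\Omega m\neq0$ for all $m\neq0$.
\item If there is a module $M\neq0$ such that $M$ and $M^\vee$ are integrable, then $T$ is standard.
\item If $T$ is bi-involutive and $T\to\End(M)$ is a bi-involutive functor, with $M\ne0$ integrable, then $T$ is standard.
\end{enumerate}
\end{lem}
\begin{proof}
{\it(i)} Suppose that $Q$ kills $\phi\neq0$. Then it kills $\Omega\phi$. But $(\Omega\phi)(a)=\phi(a\Omega)\cong\phi(\Omega)\neq0$ for all $a\neq0$, so $\Omega\phi$ generates $A^\vee$, and $Q=0$. This proves faithfulness. The transpose of $Q$ is a non-zero right module functor $A^\vee\to A$, so $T^\mo$ is standard. If $\Omega$ kills no non-zero object of $M$ and $\phi\in M^\vee$ is faithful, then $QH_\phi$ is faithful. The converse is clear.

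{\it(ii)} Let $G:M\to A$ and $H:M^\vee\to A$ be faithful module functors. Then $G\circ H^\vee:A^\vee\to A$ is a non-zero module functor. If $M$ is a right module, take its transpose.

{\it(iii)} The bi-involutive structure provides coherent unitaries $\langle m,xn\rangle\cong\langle\overline xm,n\rangle$. So if $G:M\to T$ is a faithful left module functor, then $\langle m,-\rangle\mapsto\overline{G(m)}$ is a faithful right module functor $M^\vee\to T$.
\end{proof}

\begin{ex}\label{ex:rigid}
Let $T$ be the completion of a rigid $\mathrm C^*$-tensor category with simple unit and countably many simple objects. Its maximal object is absorbing, so $A=T$. The left module functor $T\to T^\vee$, $y\mapsto(x\mapsto\Hom(1,xy))$, is bijective on simple objects, hence an equivalence. So $T$ is standard. Every unital module $M$ is normal, as balanced natural transformations on $T\times M$ are the same as natural transformations on $\{1\}\times M$. In particular, $L^2T=T$.
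\end{ex}

\begin{ex}
The unitary representations of a second countable locally compact group form a standard tensor category. This follows from Fell's absorption principle and Lemma~\ref{lem:standard}{\it(ii)}, with $M=\Hilb$.
\end{ex}

The next proposition is the source of both the units and the Morita equivalences in $\vN$. We write $E_{ij}$ for the hom-categories of a $\W$-bicategory $E$, with products $E_{ij}\times E_{jk}\to E_{ik}$.

\begin{prop}\label{prop:context}
Suppose given non-zero objects $\Omega_{ij}\in E_{ij}$ such that $u\,\Omega_{jk}\cong\Omega_{ik}\cong\Omega_{ij}\,v$ for all non-zero $u\in E_{ij}$ and $v\in E_{jk}$. Let $K_{ij}\subset E_{ij}$ be the full subcategory generated by $\Omega_{ij}$. Then, up to equivalence, the $E_{ii}$-$E_{kk}$-bimodule
\[
L_{ik}:=K_{ij}\boxtimes_{E_{jj}}K_{jk}
\]
does not depend on $j$. It is normal, and $L_{ij}\boxtimes_{E_{jj}}L_{jk}\simeq L_{ik}$.
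\end{prop}
\begin{proof}
Multiplication by a non-zero object is faithful, so $K_{ij}$ is integrable on both sides: multiply by $\Omega_{ji}$. The faithful functor $w\mapsto\Omega_{ji}\,w\,\Omega_{kj}$ on $K_{ik}$ sends $xy$ to $(\Omega_{ji}x)(y\Omega_{kj})$. By Lemma~\ref{lem:total}{\it(iii)}, the product therefore induces a faithful bimodule functor
\[
\mu:K_{ij}\boxtimes K_{jk}\to K_{ik}.
\]
We claim that, for all $i,j,l,k$, the faithful functor
\begin{equation}\label{eq:cancel}
\mu\boxtimes\id:K_{ij}\boxtimes K_{jl}\boxtimes K_{lk}\to K_{il}\boxtimes K_{lk}
\end{equation}
is an equivalence. By Lemma~\ref{lem:total}{\it(ii)}, it suffices to show that $\gamma(x,y,z):=xy\boxtimes z$ is total.

Let $\eta:F\gamma\Rightarrow F'\gamma$ be balanced. We show that it is natural with respect to $f\boxtimes\id_z$, for every morphism $f:xy\to x'y'$ of $K_{il}$. By naturality in $z$, we may take $z=uvw$, with $u=\Omega_{lj}$, $v=\Omega_{jl}$ and $w=\Omega_{lk}$. The balancings for $uv\in E_{ll}$ and for $yu\in E_{jj}$ give
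\[
\eta_{x,\,y,\,uvw}=\eta_{x,\,yuv,\,w}=\eta_{xyu,\,v,\,w},
\]
and they turn $f\boxtimes\id_z$ into $\gamma(f\id_u,\id_v,\id_w)$, where $f\id_u:xyu\to x'y'u$ is a morphism of $K_{ij}$. So the required naturality is naturality in the first variable. Since the objects $xy$ generate $K_{il}$, the transformation $\eta$ extends uniquely to a balanced natural transformation on $K_{il}\times K_{lk}$, and then uniquely to the fusion. This proves the claim.

By symmetry, $\id\boxtimes\mu$ is an equivalence from the same triple fusion to $K_{ij}\boxtimes K_{jk}$. Hence $L_{ik}$ is independent of $j$. The case $j=i$ of \eqref{eq:cancel} says that $L_{ik}$ is normal on the left, and normality on the right is symmetric. The last assertion follows from two applications of \eqref{eq:cancel}.
\end{proof}

Take for $E$ a tensor category $T$ with an absorbing object. We find that $L^2T$ is a normal bimodule, with a faithful and dominant bimodule functor $\mu:L^2T\to A$. For every normal module $M$,
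\begin{equation}\label{eq:unit}
L^2T\boxtimes_TM=A\boxtimes_TA\boxtimes_TM\simeq M,\qquad l\boxtimes m\mapsto\mu(l)m.
\end{equation}

\begin{rem}
Suppose that $A^\vee\simeq A$ as right modules, and that $T\to\End_{\text-T}(A)$ is fully faithful. Then $A^\vee\to\Func_{\text-T}(A,A^\vee)=\Bal(A,A;\Hilb)$ is fully faithful, and hence so is $\mu^\vee$. By Lemma~\ref{lem:bicom}, $L^2T=T^\ab$, as suggested in the appendix of \cite{HNP}. Defining $L^2T$ as a fusion allows us to do without these hypotheses.
\end{rem}

\begin{defn}\label{def:reduced}
A standard tensor category $L$ is \emph{reduced} if $L=L^\ab$, and the product $L\times L\to L$ is total.
\end{defn}

\begin{prop}\label{prop:reduced}
If $T$ is standard, then $L^2T$ is a reduced tensor category, and $\mu$ is a tensor functor. For $S$ and $T$ standard, restriction is an equivalence from the $2$-category of normal $S$-$T$-bimodules to that of normal $L^2S$-$L^2T$-bimodules, and it preserves fusion.
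\end{prop}
\begin{proof}
Let $L=L^2T$, and put $ll':=\mu(l)l'$. For $l=a\boxtimes b$ and $l'=c\boxtimes d$, a balancing gives
\[
\mu(l)l'=abc\boxtimes d\cong a\boxtimes bcd=l\mu(l').
\]
The faithful functor $\mu$ sends these unitaries, and the structure maps of the two actions, to associators of $T$. So they are natural in $l$ and $l'$, and all coherence diagrams commute. Thus $L$ is a tensor category, $\mu$ is a tensor functor, and the two actions of $L$ on itself are the restrictions of those of $T$. The object $\Omega\boxtimes\Omega$ is absorbing, and it generates $L$.

The functors $a\mapsto a\boxtimes\Omega$ and $a\mapsto\Omega\boxtimes a$ are faithful left and right $T$-module functors $A\to L$. Hence every integrable $T$-module has a faithful $T$-linear functor to $L$, and is integrable over $L$. This applies to $A$ and $A^\vee$, so $L$ is standard by Lemma~\ref{lem:standard}{\it(ii)}.

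For normal $T$-modules, Lemma~\ref{lem:ideal} and Proposition~\ref{prop:fusion}{\it(ii)} now give $M\boxtimes_LN=M\boxtimes_TN$. By \eqref{eq:unit}, the action is then a $T$-linear equivalence $L\boxtimes_LN\simeq N$. So the restriction of a normal module is normal and, taking $N=L$, the category $L$ is reduced. Conversely, if $N$ is a normal $L$-module, then $L\boxtimes_LN$ is a normal $T$-module whose restriction is $N$. Thus $L\boxtimes_L-$ is inverse to restriction. For bimodules, apply this on both sides.
\end{proof}

\begin{prop}\label{prop:tensor}
If $T_1$ and $T_2$ are standard, then so is $T_1\hot T_2$, and its standard form is $L^2T_1\hot L^2T_2$. Tensor products of normal modules are normal.
\end{prop}
\begin{proof}
We first show that $\Omega:=\Omega_1\otimes\Omega_2$ is absorbing. A non-zero object $x$ is a summand of some $x_1\otimes x_2$. Let $p\in\End(x_1)\sot\End(x_2)$ be the corresponding projection. Let $C_i$ be the centre of $\End(x_i)$, viewed inside $\End(x_i\Omega_i)$, and let $D_i$ be the centre of $\End(x_i\Omega_i)$. Since $\Omega_i$ is absorbing, these satisfy the hypothesis of Lemma~\ref{lem:technical} below. If a projection $q\in D_1\sot D_2$ is orthogonal to $p$, then it is orthogonal to the central support of $p$, which lies in $C_1\sot C_2$. So $q=0$. Therefore $x\Omega$ generates $A_1\hot A_2$. Having infinite multiplicity, it is isomorphic to $\Omega$. The same holds for $\Omega x$.

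The functor $Q_1\otimes Q_2$ shows that $T_1\hot T_2$ is standard. The remaining assertions follow from Lemma~\ref{lem:interchange}, with $M_i=A_i$.
\end{proof}

\subsection*{A lemma on abelian von Neumann algebras}

\begin{lem}\label{lem:technical}
For $i=1,2$, let $C_i$ and $D_i$ be commuting abelian von Neumann algebras on a separable Hilbert space. Suppose that $pq\neq0$ for all non-zero projections $p\in C_i$ and $q\in D_i$. Then $C_1\sot C_2$ and $D_1\sot D_2$ have the same property.
\end{lem}
\begin{proof}
Write $C_2\vee D_2=L^\infty(Y)$. Non-zero projections $p\in C_1\sot C_2$ and $q\in D_1\sot D_2$ are measurable fields of projections $p(y)\in C_1$ and $q(y)\in D_1$. Let $\omega$ be a faithful normal state on $C_1\vee D_1$. The functions $\omega(p(y))$ and $\omega(q(y))$ are non-zero elements of $C_2$ and $D_2$, so their supports meet in a set of positive measure. On that set, $p(y)q(y)\neq0$.
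\end{proof}

\section{The $3$-category}

By a symmetric monoidal $3$-category, we mean a commutative monoid in complete $3$-fold Segal spaces whose hom-objects are $2$-categories. This is the setting of the cobordism hypothesis \cite{Lu}. To produce one, it is enough to give a simplicial object $\X_\bullet$ in symmetric monoidal $2$-categories such that $\X_0$ is a $2$-groupoid, and the Segal maps
\begin{equation}\label{eq:segal}
\X_n\to\X_1\times_{\X_0}\cdots\times_{\X_0}\X_1
\end{equation}
to the homotopy fibre products are equivalences. Indeed, symmetric monoidal $2$-categories give rise to special $\Gamma$-objects \cite{GO}, so the nerve of $\X_\bullet$ is a commutative monoid in $3$-fold Segal spaces. Completion preserves products and hom-objects (see \cite{Ha2}). The hom-objects are the homotopy fibres of $\X_1\to\X_0\times\X_0$.

The shape of the next definition is borrowed from Haugseng's construction of Morita categories \cite{Ha1}. We place reduced categories on the diagonal, because each of them is its own identity bimodule.

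\begin{defn}
An \emph{$n$-chain} consists of small categories $M_{ij}$ for $0\le i\le j\le n$, bilinear products $M_{ij}\times M_{jk}\to M_{ik}$, and associators satisfying the pentagon axiom. We require that each $M_{ii}$ be reduced, that each $M_{ij}$ be a normal $M_{ii}$-$M_{jj}$-bimodule, and that each product $M_{ij}\times M_{jk}\to M_{ik}$ be a fusion over $M_{jj}$.

A $1$-morphism of chains is a family of functors $F_{ij}:M_{ij}\to M'_{ij}$, with unitaries $F_{ij}(x)F_{jk}(y)\cong F_{ik}(xy)$ that are natural and compatible with the associators, such that each $F_{ii}$ is an equivalence. A $2$-morphism is a family of natural transformations $\eta_{ij}$ compatible with those unitaries, such that each $\eta_{ii}$ is unitary. We write $\X_n$ for the resulting $2$-category.
\end{defn}

An order preserving map $f:[m]\to[n]$ induces a $2$-functor $\X_n\to\X_m$, given by $(M_{ij})\mapsto(M_{f(i)f(j)})$. This makes $\X_\bullet$ into a strict simplicial object.

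\begin{thm}\label{thm:3cat}
$\X_\bullet$ defines a symmetric monoidal $3$-category $\vN$. Its objects are the reduced tensor categories, and $\Hom(T,S)$ is the $2$-category of normal $S$-$T$-bimodules. Composition is fusion, the identity of $T$ is the bimodule $T$, and the monoidal structure is $\hot$.
\end{thm}
\begin{proof}
\underline{Fibres.} The $2$-category $\X_0$ consists of reduced categories, tensor equivalences, and unitary monoidal natural transformations, so it is a $2$-groupoid. An object of $\X_1$ is a pair of reduced categories and a normal bimodule between them. Bimodules can be pulled back along tensor equivalences, and the structure maps of a $1$-morphism in $\X_1$ can be transported along unitary monoidal transformations of $F_{00}$ and $F_{11}$. In other words, equivalences and invertible $2$-morphisms lift along $\X_1\to\X_0\times\X_0$. The homotopy fibres of that map, and the homotopy fibre products in \eqref{eq:segal}, may therefore be computed strictly. The strict fibres are the $2$-categories of normal bimodules, bimodule functors, and bimodule natural transformations.\medskip

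\noindent\underline{The Segal condition.} Put $M_i:=M_{i-1,i}$. In a chain, the iterated product
\[
\pi_{ij}:M_{i+1}\times\cdots\times M_j\to M_{ij}\qquad(i<j)
\]
is an iterated fusion, and hence is total.

Given composable normal bimodules $M_1,\ldots,M_n$, define $M_{ij}:=M_{i+1}\boxtimes\cdots\boxtimes M_j$ for $i<j$. These bimodules are normal. The products are the actions if $i=j$ or $j=k$, and are provided by Proposition~\ref{prop:assoc}{\it(iii)} otherwise. On the objects $m_{i+1}\boxtimes\cdots\boxtimes m_j$, the associators are given by rebracketing, by the balancings, and by the associators of the actions. They extend uniquely by totality. The pentagons may be checked on the same objects, where they reduce to the axioms of bimodules and of balanced functors. So \eqref{eq:segal} is surjective on objects.

Now take two chains, and a $1$-morphism between their images under \eqref{eq:segal}. Use the equivalences $F_{ii}$ to view the entries of the second chain as bimodules over the $M_{ii}$. Proposition~\ref{prop:assoc}{\it(i)} gives functors $F_{ij}$ with
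\[
F_{ij}\circ\pi_{ij}\cong\pi'_{ij}\circ(F_{i,i+1}\times\cdots\times F_{j-1,j}),
\]
and totality gives their structure maps and the required identities. So \eqref{eq:segal} is surjective on $1$-morphisms. Finally, the components $\eta_{i-1,i}$ of a $2$-morphism induce balanced natural transformations between such composites, and each of these comes from a unique $\eta_{ij}$. So \eqref{eq:segal} is bijective on $2$-morphisms.\medskip

\noindent\underline{The monoidal structure.} By Proposition~\ref{prop:tensor} and Lemma~\ref{lem:interchange}, the entrywise tensor product $(M_{ij}\hot M'_{ij})$ of two chains is a chain. The unit is the chain with all entries $\Hilb$. The coherence data for $\hot$ on $\W$-categories are obtained by rebracketing and permuting elementary tensors, and these operations commute with tensor products of bilinear functors. Applied entrywise, they make $\X_n$ a symmetric monoidal $2$-category. As the simplicial maps only relabel entries, they preserve this structure strictly.
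\end{proof}

We regard an arbitrary standard tensor category $T$ as the object $L^2T$ of $\vN$. By Propositions~\ref{prop:reduced} and~\ref{prop:tensor}, morphisms, composites and tensor products may then be computed in terms of $T$ itself. By Examples~\ref{ex:hilb} and~\ref{ex:rigid}, $\Hom(\Hilb,\Hilb)$ is the $2$-category of small $\W$-categories, with composition $\hot$. This proves Theorem~\ref{A}, except for its last sentence, which is Corollary~\ref{cor:closed} below.

\section{Commutants}

It was pointed out in \cite{HP2} that there is no formal reason for a double commutant to be a bicommutant category. For standard categories, we deduce it from the following uniqueness statement, in the spirit of the Stone--von Neumann theorem.

\begin{lem}\label{lem:SvN}
Let $T$ be standard, and let $G,G':M\to A$ be faithful left module functors. Then the module functors $m\mapsto G(m)\Omega$ and $m\mapsto G'(m)\Omega$ are isomorphic.
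\end{lem}
\begin{proof}
Let $\phi$ be the maximal object of $A^\vee$, and put $Y:=Q\circ H_\phi:A\to A$, with $H_\phi$ as in \eqref{eq:coinduced}. This is a faithful module functor. For every faithful module functor $X:N\to A$, the composite $\phi\circ X$ is the maximal object of $N^\vee$. Hence $Y\circ X\cong Q\circ H_{\phi\circ X}$ is independent of $X$, up to isomorphism. In particular, $Y\circ G\cong Y\circ G'$.

Now take $N=A$, and compare $X=\id_A$ with right multiplication by $\Omega$. We obtain isomorphisms of module functors $Y(a)\cong Y(a\Omega)\cong a\,Y(\Omega)$. Since $Y(\Omega)\ne0$, we have $Y(\Omega)\cong\Omega\,Y(\Omega)\cong\Omega$. So $Y$ is right multiplication by $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Consider the left $T$-modules $X_0:=T$ and $X_1:=M$. Put $E_{ij}:=\Func_T(X_i,X_j)$, with product $uv:=v\circ u$. Then $E_{00}=T$, $E_{01}=M$, and $E_{11}=S:=(T')^\mo$.

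Every non-zero object of $E_{ij}$ is a faithful functor. For $i=0$, this holds because $T$ has no zero divisors and $M$ is integrable. For $i=1$, a module functor that kills some $m\neq0$ also kills the generator $\Omega m$. So products of non-zero objects of $E$ are non-zero. Note also that every $G\in E_{10}$ takes its values in $A$, since $G(\Omega m)\cong\Omega G(m)$.

Choose non-zero objects $g_i\in E_{i0}$ and $m_j\in E_{0j}$, and put
\[
\Omega_{ij}:=g_i\,\Omega\,m_j.
\]
Up to isomorphism, $g_i\Omega$ does not depend on $g_i$. For $i=0$ this is the absorbing property, and for $i=1$ it is Lemma~\ref{lem:SvN}. Likewise, $\Omega m_j$ does not depend on $m_j$, as it is the maximal object of $A$ or of $M$. Since $u\,\Omega_{jk}=(ug_j)\Omega m_k$, and similarly on the other side, the hypothesis of Proposition~\ref{prop:context} holds. In particular, $S$ has an absorbing object. In the notation of that proposition,
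\[
L_{00}=L^2T,\qquad L_{11}=L^2S,\qquad L_{01}=A\boxtimes_TM\simeq M.
\]

{\it(i)} The functor $m\mapsto g_1m$ is a faithful right $S$-module functor $M\to S$. The functor $\phi\mapsto(Q\circ H_\phi)\,m_1$ is a left $S$-module functor $M^\vee\to S$. It is faithful, because the objects $am$ generate $M$, so that $H_\phi\neq0$ for $\phi\neq0$. By Lemma~\ref{lem:standard}, $S$ and $T'$ are standard. The bimodule $M\simeq L_{01}$ is normal. For $m\neq0$, the object $m\,\Omega_{11}\cong\Omega_{01}$ generates $M$, so $M$ is irreducible over $T'$.

{\it(ii)} By Proposition~\ref{prop:context}, $M\boxtimes_SL_{10}\simeq L^2T$ and $L_{10}\boxtimes_TM\simeq L^2S$.

{\it(iii)} By {\it(ii)}, $-\boxtimes_TM$ is an equivalence from normal right $T$-modules to normal right $S$-modules. By \eqref{eq:unit}, it sends $L^2T$ to $M$, compatibly with the left actions of $T$. It therefore induces an equivalence
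\begin{equation}\label{eq:bicommutant}
\End_{\text-T}(L^2T)\simeq\End_{\text-S}(M)=T''
\end{equation}
that is compatible with the functors from $T$.

{\it(iv)} By {\it(i)} and {\it(iii)}, it suffices to show that the right action of $S$ on $L^2S$ is an equivalence $T'\to\End_S(L^2S)$. The equivalence $M\boxtimes_S-$ identifies that functor with the identity of $T'=\End_T(M)$.
\end{proof}

\begin{cor}\label{cor:closed}
The commutant of a standard bicommutant category $T$ is a standard bicommutant category, equivalent to $T^\mo$ in $\vN$. The standard bicommutant categories span a full symmetric monoidal subcategory of $\vN$.
\end{cor}
\begin{proof}
The first claim follows from Theorem~\ref{B}. For the second, let $T_i\to\Bim(R_i)$ be standard bicommutant categories. By Proposition~\ref{prop:tensor}, $T:=T_1\hot T_2$ is standard, and $(R_1\sot R_2)\Mod$ is a normal module. It is irreducible and bi-involutive. By two applications of Theorem~\ref{B}, $T''\to\Bim(R_1\sot R_2)$ is a standard bicommutant category, equivalent to $T$ in $\vN$. The same argument applies to the unit $\Hilb$.
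\end{proof}

\section{Dualizability}

In this section, $T$ is a unital standard tensor category, and $L:=L^2T$. We write
\[
Z(T):=\End_{T\text-T}(L)
\]
for the endomorphisms of the identity $1$-morphism of $T$. This category is braided by the interchange law, and it depends only on the equivalence class of $T$ in $\vN$.

For a standard bicommutant category, it is the Drinfeld centre. Indeed, by \eqref{eq:bicommutant}, the right module endofunctors of $L$ are the functors $l\mapsto zl$ with $z\in T$, and a compatible left module structure on such a functor is a half-braiding on $z$. On a product $ll'$, the interchange isomorphism is the composite $zw\,ll'\cong(zl)(wl')\cong wz\,ll'$, in which $w$ is moved past $l$ and then back past $zl$. This is the half-braiding of $w$ with $z$.

\begin{defn}\label{def:split}
$T$ is \emph{split} if the functor $A\times A\to A$, $(a,b)\mapsto a\Omega b$, is spatial.
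\end{defn}

Equivalently, $(x,y)\mapsto xly$ is spatial on $T\times T$ for every $l\in L$. In one direction, embed $\mu(l)$ into $\Omega\Omega\Omega$, and consider $(x\Omega)\Omega(\Omega y)$. In the other, take $l=\Omega\boxtimes\Omega$ and apply $\mu$.

So if $T$ is split, the formula $xly$ makes $L$ into a left $T\hot T^\mo$-module $C$, and into a right $T^\mo\hot T$-module $D$. They are irreducible, since $\Omega l\Omega\cong\Omega\boxtimes\Omega$ for $l\neq0$, and integrable by Lemma~\ref{lem:standard}{\it(i)}. They are also normal: a balanced natural transformation on $(A\hot A)\times C$ restricts to one on $A\times L\times A$, and $A\times L\times A\to L$ is total. We thus have $1$-morphisms
\[
C:\Hilb\to T\hot T^\mo,\qquad D:T^\mo\hot T\to\Hilb,
\]
and the category of endomorphisms of each of them is $Z(T)$.

\begin{prop}\label{prop:dual}
$T$ is dualizable if and only if it is split. In that case its dual is $T^\mo$, with coevaluation $C$ and evaluation $D$.
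\end{prop}
\begin{proof}
Let $T$ be split. We must show that
\begin{equation}\label{eq:snake}
(L\hot D)\boxtimes_{T\hot T^\mo\hot T}(C\hot L)\simeq L
\end{equation}
as bimodules; the other zigzag identity is the same statement for $T^\mo$. The product $l_1l_2l_3l_4\in L$ is spatial in $(l_1,l_3)$ and in $(l_2,l_4)$. It therefore defines a balanced functor
\[
\beta:(L\hot D)\times(C\hot L)\to L,\qquad(l_1\otimes l_3,\,l_2\otimes l_4)\mapsto l_1l_2l_3l_4,
\]
compatible with the outer actions. It is total, because a balanced natural transformation restricts to one on $L\times L\times L\times L$, and the fourfold product is total.

Choose a faithful module functor $H:C\to T\hot T^\mo$. Then $H\otimes\mu$ is a faithful module functor on $C\hot L$. In $T\hot T^\mo$, we have isomorphisms of balanced functors
\[
(\mu\otimes\mu)\Big((l_1\otimes l_3)\big(H(l_2)\otimes\mu(l_4)\big)\Big)
\cong\big(\mu(l_1)\otimes\mu(l_3l_4)\big)H(l_2)
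\cong H(l_1l_2l_3l_4).
\]
Both $\mu\otimes\mu$ and $H$ are faithful. By Lemma~\ref{lem:total}{\it(iii)}, $H$ lifts to a faithful functor $L\to L\hot D$ as in Proposition~\ref{prop:fusion}{\it(ii)}. So $\beta$ is a fusion, which proves \eqref{eq:snake}.

Conversely, let $T^*$ be a dual of $T$, with coevaluation $C_0$ and evaluation $D_0$, so that $L\simeq(L\hot D_0)\boxtimes(C_0\hot L)$. Choose faithful module functors $G$ on $D_0$ and $H$ on $C_0$. Definition~\ref{def:fusion}, applied to $\mu\otimes G$ and $H\otimes\mu$, gives a faithful functor $L\to T\hot T^*\hot T$. It turns the left action of $T$ into left multiplication on the first factor, and the right action into right multiplication on the last factor. This pair of actions is spatial, so $T$ is split.
\end{proof}

If a $2$-morphism of $\vN$ has a right adjoint, then that is also a left adjoint, as one sees by applying $*$ to the unit and counit.

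\begin{defn}\label{def:finite}
A $2$-morphism of $\vN$ is \emph{finite} if it has an adjoint. A $1$-morphism is \emph{finite} if it has a right adjoint whose unit and counit are finite.
\end{defn}

The adjoints of that unit and counit exhibit the right adjoint as a left adjoint too, so it is again finite. Finite morphisms include the equivalences, and are closed under composition and tensor product. Hence an object is fully dualizable in the sense of \cite[\S2.3]{Lu} if and only if it has a dual with finite evaluation and coevaluation.

The following is a unitary form of a special case of the results of \cite{DSS}.

\begin{lem}\label{lem:regular}
If $S$ is a fusion category, then $X:={}_SS_\Hilb$ and $Y:={}_\Hilb S_S$ are finite.
\end{lem}
\begin{proof}
We have $Y\circ X=S$ and $X\circ Y=S\hot S$. The unit $u:\Hilb\to S$ and the product $\pi:S\hot S\to S$ exhibit $Y$ as a right adjoint of $X$. It suffices to show that they are finite. For $u$, the adjoint is $\Hom(1,-)$.

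View $\pi$ as a functor of $S\hot S^\mo$-modules. On objects of finite length, the spherical traces make the hom-spaces into Hilbert spaces, for which Frobenius reciprocity is unitary. Define a right adjoint $\pi^\dagger$ by natural unitaries $\Hom(d,\pi^\dagger s)\cong\Hom(\pi d,s)$. Its canonical module structure, for which the unit and counit are module natural transformations, is given by
\begin{align*}
\Hom(d,e\,\pi^\dagger s)\cong\Hom(\overline ed,\pi^\dagger s)&\cong\Hom(\overline e\,\pi d,s)\\
&\cong\Hom(\pi d,es)\cong\Hom(d,\pi^\dagger(es)),
\end{align*}
for $e\in S\hot S^\mo$. Every step is unitary, so the module structure is unitary. There are only finitely many simple objects, so the adjunction extends to countable direct sums.
\end{proof}

\begin{lem}\label{lem:finite}
A small category $P$ that is finite as a $1$-morphism $\Hilb\to\Hilb$ is generated by finitely many simple objects.
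\end{lem}
\begin{proof}
Let $P^*$ be its adjoint, let $u:\Hilb\to P^*\hot P$ be the unit, and let $u^\dagger$ be the adjoint of $u$. As a Banach space, $\End(u(\mathbb C))$ is isomorphic to the Hilbert space $u^\dagger u(\mathbb C)$. A reflexive von Neumann algebra is finite dimensional, so $u(\mathbb C)$ is a finite sum of simple objects. Minimal projections of a spatial tensor product lie in the tensor product of the atomic parts. So $u(\mathbb C)=\bigoplus_{i=1}^nq_i\otimes p_i$, with $q_i$ and $p_i$ simple. By the zigzag identity, every object of $P$ is a sum of copies of the $p_i$.
\end{proof}

We now prove Theorem~\ref{C}. The argument applies to every unital standard $T$.

\begin{proof}[Proof of Theorem~\ref{C}]
Part {\it(i)} is Proposition~\ref{prop:dual}, so we may assume that $T$ is split. Put $S:=Z(T)^\mo$. By Theorem~\ref{B}, the category $C$ is an invertible $(T\hot T^\mo)$-$S$-bimodule, so that
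\begin{equation}\label{eq:double}
T\hot T^\mo\simeq S\quad\text{in }\vN.
\end{equation}

{\it(ii)} Suppose that $Z(T)$ is a fusion category. The coevaluation $C\simeq C\boxtimes_SS$ is the composite of ${}_SS_\Hilb$ with the equivalence \eqref{eq:double}, and is therefore finite by Lemma~\ref{lem:regular}. By the mirror argument, so is $D$. Hence $T$ is fully dualizable.

Conversely, let $T$ be fully dualizable. Duality data are unique up to equivalence, so $C$ is finite. Let $C^R$ be its adjoint, with counit $\varepsilon$. By Lemma~\ref{lem:finite}, $P:=C^R\circ C$ is generated by finitely many simple objects. The adjunction gives an equivalence
\begin{equation}\label{eq:circle}
P=\Hom(\id_\Hilb,C^R\circ C)\;\simeq\;\End(C)=Z(T),\qquad p\mapsto(\varepsilon\, C)\circ(C\,p).
\end{equation}
A simple object $p\in P$ is finite as a functor $\Hilb\to P$, and $\varepsilon$ is finite. So the image of $p$ has an adjoint, that is, it is a dualizable object of $Z(T)$. The unit of $Z(T)$ is simple, because a non-trivial projection in its endomorphism algebra would decompose the irreducible module $C$. Thus $Z(T)$ is a fusion category.

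The equivalence \eqref{eq:circle} is compatible with tensor products, since coevaluations, their adjoints, and counits are. So the braided functor $Z(T)\hot Z(T^\mo)\to Z(T\hot T^\mo)$ is an equivalence. By \eqref{eq:double}, its target is the Drinfeld centre of the fusion category $S$, which has no non-trivial transparent simple objects \cite{Mu}. Hence neither does $Z(T)$, and $Z(T)$ is modular.

{\it(iii)} If $Z(T)\simeq\Hilb$, then $T$ is invertible by \eqref{eq:double}. If $T$ is invertible, then $C$ is an equivalence, so $Z(T)=\End(C)\simeq\End(\id_\Hilb)=\Hilb$.
\end{proof}

\begin{rem}
In the framed bordism category, the boundary of a disc is the composite of the coevaluation with its adjoint. So \eqref{eq:circle} says that the field theory generated by $T$ assigns $Z(T)$ to that circle.
\end{rem}

\section{Fusion categories and conformal nets}

Theorem~\ref{D} is the conjunction of the two results in this section.

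\begin{prop}
Let $\cC$ be a fusion category, with a bi-involutive representation $\cC\to\Bim(R)$ on a hyperfinite factor. Then $\cC$ and $\cC'$ are fully dualizable standard bicommutant categories.
\end{prop}
\begin{proof}
By Example~\ref{ex:rigid}, $\cC$ is standard, $R\Mod$ is normal, and $L^2\cC=\cC$. So $\cC''\simeq\cC$ by \eqref{eq:bicommutant}, which recovers the main theorem of \cite{HP1}. Every bilinear functor on $\cC\times\cC$ is spatial, as one may test this on a generator with finite dimensional endomorphism algebra. So $\cC$ is split.

Every object $z\in Z(\cC)$ is a summand of the induced object $\bigoplus_c c\,z\,\overline c$, with $c$ ranging over the simple objects, and the latter is a direct sum of central objects of finite length. So $Z(\cC)$ is the completion of the usual Drinfeld centre, which is a fusion category \cite{Mu}. By Theorem~\ref{C}, $\cC$ is fully dualizable. By Corollary~\ref{cor:closed}, so is $\cC'\simeq\cC^\mo$.
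\end{proof}

Now let $\cA$ be an irreducible conformal net in the sense of \cite{BDH1}. It assigns factors to intervals, and homomorphisms to orientation preserving embeddings. We use three of its properties. \emph{Strong additivity} says that $\cA(I\cup J)=\cA(I)\vee\cA(J)$ for adjacent intervals. The \emph{split property} says that, for disjoint subintervals $I$ and $J$ of an interval $K$, the product map extends to $\cA(I)\sot\cA(J)\to\cA(K)$. \emph{Haag duality} says that the algebras of complementary intervals of the circle are each other's commutants on the vacuum sector.

Identify the circle with $[-1,1]/(-1\sim1)$, put $R:=\cA([0,1])$, and identify $\cA([-1,0])$ with $R^{\mathrm{op}}$ by reflection. The vacuum sector is $L^2R$. The category of \emph{solitons} is the full subcategory $T_\cA\subset\Bim(R)$ of those bimodules whose two actions extend to compatible actions of $\cA(I)$, for all intervals $I$ of the circle whose interior does not contain the point $\pm1$. Let $T_\cA^-$ be defined in the same way, using the point $0$.

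Assume that $\cA$ has finite index. By \cite[Thm.~A]{H2}, the forgetful functor $T_\cA'\to\Bim(R)$ is fully faithful with image $T_\cA^-$, the category $T_\cA$ is a bicommutant category, and its Drinfeld centre is $\Rep(\cA)$. The latter is a fusion category \cite{KLM,BDH1}.

\begin{thm}
If $\cA$ has finite index, then $T_\cA$ is a fully dualizable standard bicommutant category. It is invertible if and only if $\Rep(\cA)\simeq\Hilb$.
\end{thm}
\begin{proof}
By Theorem~\ref{C} and the facts just recalled, it is enough to show that $T_\cA$ is standard and split, and that $R\Mod$ is normal. Let $A\subset T_\cA$ be the full subcategory of bimodules whose actions extend to the factor $\cA([-1,1])$. By strong additivity, $A=\cA([-1,1])\Mod$. In particular, it is generated by any of its non-zero objects.\medskip

\noindent\underline{An absorbing object} (as in \cite{H2}). Let $\rho:R\to R$ be induced by a diffeomorphism $[0,1]\to[0,\frac12]$ that is the identity near $0$. Put $\Omega_l:={}_\rho L^2R$ and $\Omega_r:=L^2R_\rho$. If $X$ is a soliton, then $X\boxtimes_R\Omega_r=X_\rho$ is the pullback of $X$ along a diffeomorphism $[-1,1]\to[-\frac12,1]$, and so lies in $A$. Similarly, $\Omega_l\boxtimes_RX={}_\rho X$ lies in $A$. Both are non-zero if $X$ is. Hence $\Omega:=\Omega_l^{\oplus\infty}\cong\Omega_r^{\oplus\infty}$ is absorbing, and $A=T_\cA^\ab$.\medskip

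\noindent\underline{$T_\cA$ is standard.} Let $\theta:[-1,1]\to[0,1]$ be a diffeomorphism that is the identity near $1$. Pullback is an equivalence $\theta^*:R\Mod\to A$. We have $\theta^*K=Y\boxtimes_RK$, where $Y$ is $L^2R$ with $\cA([-1,1])$ acting on the left through $\theta$. Regard $Y$ as an $R$-$R$-bimodule, on which $\cA([-1,0])$ acts by bimodule endomorphisms.

Since $\theta$ is the identity near $1$, this bimodule lies in $T_\cA^-$. So it has a half-braiding $Y\boxtimes_RX\cong X\boxtimes_RY$ with the solitons $X$. As $T'_\cA\to\Bim(R)$ is full, the half-braiding commutes with $\cA([-1,0])$. It therefore makes $\theta^*$ into an equivalence of left $T_\cA$-modules
\begin{equation}\label{eq:soliton}
R\Mod\simeq A.
\end{equation}
In particular $R\Mod$ is integrable, and $T_\cA$ is standard by Lemma~\ref{lem:standard}{\it(iii)}.\medskip

\noindent\underline{$R\Mod$ is normal.} The objects $\Omega_l$, $\Omega_r$ and $\Omega_l\boxtimes_R\Omega_r={}_\rho L^2R_\rho$ all have the vacuum sector as underlying Hilbert space. By Haag duality and strong additivity,
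\begin{gather*}
\End(\Omega_l)=\cA([\tfrac12,1]),\qquad\End(\Omega_r)=\cA([-1,-\tfrac12]),\\
\End(\Omega_l\boxtimes_R\Omega_r)=\cA([-\tfrac12,\tfrac12])'=\End(\Omega_l)\vee\End(\Omega_r).
\end{gather*}
Let $F$ and $F'$ be functors on $A$, and let $\eta_{a,b}:F(a\boxtimes_Rb)\to F'(a\boxtimes_Rb)$ be natural. Then $\eta_{\Omega_l,\Omega_r}$ commutes with all the endomorphisms of the generator $\Omega_l\boxtimes_R\Omega_r$. It extends uniquely to a natural transformation $F\Rightarrow F'$, which restricts to $\eta$ because $\Omega_l$ and $\Omega_r$ are generators. So $A\times A\to A$ is total. Thus $L^2T_\cA=T_\cA^\ab$, and $R\Mod$ is normal by \eqref{eq:soliton}.\medskip

\noindent\underline{$T_\cA$ is split.} We test this on the generators $\Omega_l$ and $\Omega_r$. On $\Omega_l\boxtimes_R\Omega\boxtimes_R\Omega_r={}_\rho\Omega_\rho$, their endomorphism algebras act through the subalgebras $\cA([\frac12,1])$ and $\cA([-1,-\frac12])$ of $\cA([-1,1])$, which acts normally on $\Omega$. By the split property of $\cA$, these actions extend to the spatial tensor product.
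\end{proof}

\end{document}
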